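\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\mathfrak p}
\newcommand{\M}{\mathcal M}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewenvironment{proof}{\par\noindent{\bf Proof:}\ }%
  {\hfill$\blacksquare$\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf The interpolation threshold for property (T)\\[2mm]
in rank one and fixed points on\\[2mm]
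noncommutative $L^p$-spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.78\linewidth}\small
{\bf Abstract}\\
Let $G$ be $\Sp(n,1)$, $n\geq 2$, or $F_4^{-20}$, and put
$(Q,a)=(4n+2,5)$ or $(22,9)$, respectively. Consider the isometric
Banach representations of $G$ obeying the norm estimate that
interpolation with a unitary representation gives at the parameter
$\theta$. We prove that all affine actions with such linear parts
have fixed points if and only if
$\sin(\pi\theta/2)>\sin(\pi/Q)/\sin(a\pi/Q)$.
This yields an explicit interval of $p$ for which $G$ and its lattices
have the fixed point property on every noncommutative $L^p$-space.
For $\Sp(2,1)$ and $p\geq2$, that property holds exactly when $p<10$.
\end{minipage}
\end{center}

{\small\tableofcontents}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
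%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Fixed points on $L^p$-spaces}

\begin{definition}
Let $E$ be a complex Banach space. A {\bf representation} of a locally
compact group on $E$ is a strongly continuous homomorphism $\sigma$ to
the linear isometries of $E$. An {\bf affine action} with linear part
$\sigma$ is a continuous action $\tau(g)v=\sigma(g)v+b(g)$. The group
has the {\bf fixed point property} on $E$ if each of its affine actions
on $E$ fixes a point.
\end{definition}

For second countable groups, the fixed point property on Hilbert spaces
is Kazhdan's property (T). Up to local isomorphism, the simple Lie
groups of real rank one with property (T) are $\Sp(n,1)$, $n\geq2$, and
$F_4^{-20}$ (\cite{Kostant}, \cite{BHV}). Throughout the paper, $G$ is
one of these groups, and
\[
(Q,a)=(4n+2,\,5)\ \text{ for }\Sp(n,1),\qquad
(Q,a)=(22,\,9)\ \text{ for }F_4^{-20}.
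\]
The number $Q$ is the conformal dimension of the boundary of $G$.

\begin{theorem}\label{known}
There is a number $p_G$, $2<p_G\leq Q$, such that for $1<p<\infty$ the
group $G$ has the fixed point property on commutative $L^p$-spaces if
and only if $p<p_G$. Every lattice in $G$ has the same critical exponent,
and is $L^p$-integrable for $p<p_G$.
\end{theorem}

\begin{proof}
See \cite{MS}. The lower bound comes from a perturbation argument of
Fisher and Margulis (\cite{BFGM}). The upper bound is due to Pansu
(\cite{Pansu}; see also \cite{CTV}).
\end{proof}

Marrakchi and de la Salle ask for the value of $p_G$
(\cite[Section 8]{MS}). The question makes sense for larger classes of
spaces, in particular for the spaces $L^p(\M)$ of von Neumann algebras
$\M$. There, Olivier has shown that property (T) gives a spectral gap
(\cite{Olivier}). Fixed points are obtained in \cite{MS} in two cases:
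for Schatten classes with $1<p\leq2$, and for $p\geq2$ when the linear
part comes from automorphisms preserving a faithful normal state. For
arbitrary actions of $G$ on $L^p(\M)$, I know of no earlier explicit
range of $p\neq2$.

\subsection{Interpolated representations}

For $f\in L^1(G)$, let $\|f\|_*$ be the supremum of $\|\sigma(f)\|$ over
all unitary representations $\sigma$. Clearly, $\|f\|_*\leq\|f\|_1$.

\begin{definition}
Let $0<\theta\leq1$. A representation $\sigma$ is
{\bf $\theta$-unitary} if there is a constant $C$ such that
\begin{equation}\label{theta}
\|\sigma(f)\|\leq C\,\|f\|_1^{1-\theta}\,\|f\|_*^{\theta}
\qquad\text{for all }f\in L^1(G).
\end{equation}
\end{definition}

\begin{remark}
If $G$ is represented compatibly on a Banach space $E_0$ and a Hilbert
space $E_1$, then its representation on the complex interpolation space
$[E_0,E_1]_\theta$ is $\theta$-unitary. Such a space is
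$\theta$-Hilbertian in the sense of Pisier (\cite{Pisier}), and it is
uniformly convex (\cite{CR}). Every representation on $L^p(\M)$,
$2\leq p<\infty$, is $2/p$-unitary (Proposition \ref{mazur}). Condition
\eqref{theta} passes to subquotients and to smaller values of $\theta$.
\end{remark}

\subsection{The threshold}

Define $\theta_*\in(0,1)$ and $p_*$ by
\begin{equation}\label{threshold}
\sin\frac{\pi\theta_*}{2}=\frac{\sin(\pi/Q)}{\sin(a\pi/Q)},
\qquad p_*=\frac2{\theta_*}.
\end{equation}

\begin{theorem}\label{main}
Let $G$ be $\Sp(n,1)$, $n\geq2$, or $F_4^{-20}$.
\begin{description}
\item[(i)] If $\theta>\theta_*$, every affine action of $G$ with
$\theta$-unitary linear part has a fixed point.
\item[(ii)] There is an affine action of $G$ with $\theta_*$-unitary
linear part and no fixed point.
\item[(iii)] There are compatible representations on a Banach space
$E_0$ and a Hilbert space $E_1$ such that, for each $\theta<\theta_*$,
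the representation on $[E_0,E_1]_\theta$ is the linear part of an affine
action with no fixed point.
\end{description}
\end{theorem}

\begin{proof}
See Theorems \ref{fixed} and \ref{sharp}.
\end{proof}

Here are some values of $p_*$.
\[
\begin{array}{c|ccccc}
G&\Sp(2,1)&\Sp(3,1)&\Sp(4,1)&\Sp(n,1),\ n\to\infty&F_4^{-20}\\ \hline
Q&10&14&18&\infty&22\\
p_*&10&12.58\ldots&13.73\ldots&
\pi/\arcsin\frac15=15.60\ldots&21.10\ldots
\end{array}
\]
Thus Pansu's actions, which correspond to $\theta<2/Q$, are extremal
among the interpolated ones only for $\Sp(2,1)$.

\begin{theorem}\label{mainnc}
Let $\M$ be any von Neumann algebra, and let
$\frac{p_*}{p_*-1}<p<p_*$. Then $G$ and all its lattices have the fixed
point property on $L^p(\M)$. For $2\leq p<\infty$, the group $\Sp(2,1)$,
or any lattice in it, has the fixed point property on all noncommutative
$L^p$-spaces if and only if $p<10$.
\end{theorem}

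\begin{proof}
See Subsection \ref{ncproof}.
\end{proof}

As an application, an operator which commutes with a unitary
representation of a lattice modulo the Schatten class $S^p$,
$2\leq p<p_*$, is an $S^p$-perturbation of an operator which commutes
with it exactly (Corollary \ref{schatten}).

\begin{remark}
For $G\neq\Sp(2,1)$, this paper does not decide the fixed point property
on $L^p$-spaces, commutative or not, in the range $p_*\leq p<Q$. By
Theorem \ref{main}, the estimate \eqref{theta} alone cannot give it.
Also, we do not claim that every representation on a $\theta$-Hilbertian
space is $\theta$-unitary.
\end{remark}

\subsection{Reproducing kernels and fixed points}

Let us outline the argument. An affine action with $\theta$-unitary
linear part has a harmonic orbit map $u$, defined on the symmetric space
of $G$. We construct convolution kernels $S_m$ with $S_m\,du=du$ and
$\|S_m\|_1^{1-\theta}\|S_m\|_*^\theta\to0$. Then \eqref{theta} forces
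$du=0$.

The kernels are built from functions of the Hodge Laplacian, whose
eigenvalue on 1-forms we write as $(s-1)(Q-1-s)$. Harmonic forms
correspond to $s=1$. The $L^1$-norm of a kernel is governed by the size
of its multiplier on the strip $0\leq\Re s\leq Q$. After two unwanted
series of representations are removed, the norm $\|\cdot\|_*$ is governed
by its size on the cross
\begin{equation}\label{cross}
[a,Q-a]\ \cup\ \{\Re s=Q/2\}.
\end{equation}
The number $\theta_*$ is the harmonic measure of this cross in the
strip, seen from $s=1$. Conversely, every point of the cross does come
from a unitary representation, and this produces the actions without
fixed points.

Several ingredients are known. Spectral gaps are transferred to Banach
spaces by interpolation in \cite{Pisier} and \cite{LS}, and by Mazur maps
in \cite{BFGM} and \cite{Olivier}. Harmonic representatives of Banach
cocycles appear in \cite{MS}. The $L^1$-estimates follow the finite
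propagation method of \cite{CGT} and \cite{Taylor}. The operator $D$ of
Subsection \ref{hermitian} underlies Corlette's Bochner formula
(\cite{Corlette}), and the eigenvalue bounds it gives are contained in
the classification of the unitary dual (\cite{Kostant}, \cite{BS},
\cite{BSB}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{One-forms with coefficients in a representation}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Invariant operators}\label{invariant}

Put $r=4$ for $\Sp(n,1)$, and $r=8$, $n=2$ for $F_4^{-20}$. Then
$Q=r(n+1)-2$. We write
\[
\rho=Q/2,\qquad \kappa=\rho-1.
\]
Let $X=G/K$ be the symmetric space, with curvature in $[-4,-1]$, base
point $o$ and tangent space $\p=T_oX$. A ball of radius $R$ has volume at
most $Ce^{QR}$. We identify $\p$ with its dual, denote the adjoint of $d$
by $\delta$, and put $\Delta=d\delta+\delta d$.

A section of the bundle associated with a $K$-module $W$ is a function
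$\omega:G\to W$ with $\omega(gk)=k^{-1}\omega(g)$. A {\bf kernel} is an
integrable function $S:G\to\operatorname{Hom}(W,W')$ with
$S(khk')=kS(h)k'$. It acts on bounded sections by
\[
(S\omega)(g)=\int_G S(h)\,\omega(gh)\,dh .
\]
The norm $\|S\|_1$ is submultiplicative under composition.

Given a representation $\sigma$ on $E$, an element
$\alpha\in(E\otimes W)^K$ defines the bounded $E$-valued section
$g\mapsto\sigma(g)\alpha$. On such sections, $S$ acts by the operator
$\sigma(S)=\int\sigma(h)\otimes S(h)\,dh$. This operator factors through
the projection of $E\otimes W$ onto its $K$-invariants. Therefore, to
bound $\|\cdot\|_*$ for all matrix entries of $S$, it suffices to bound
$\sigma(S)$ on $(E\otimes W)^K$ for irreducible unitary $\sigma$. We
denote the supremum of these operator norms by $\|S\|_*$.

Invariant differential operators act in the same way on
$(E\otimes W)^K$, when $E$ is a Harish-Chandra module. Formal adjoints
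remain adjoint under any invariant pairing of such modules. We write
\[
C^0(E)=E^K,\qquad C^1(E)=(E\otimes\p)^K .
\]

\subsection{Three principal series}

Fix a unit vector $\xi\in\p$. Let $M\subset K$ be its stabilizer, and
$G=N\exp(\R\xi)K$ the Iwasawa decomposition. Then
$\p=\p_0\oplus\p_1\oplus\p_2$, where $(\operatorname{ad}\xi)^2=j^2$ on
$\p_j$. The three summands have dimensions $1$, $r(n-1)$, $r-1$, and are
absolutely irreducible $M$-modules. Let $P_j$ be the orthogonal
projection onto $\p_j$.

Let $y$ be the function on $X$ equal to $e^t$ on the horosphere
$N\exp(t\xi)o$. Let $x:X\to N\to N/[N,N]\cong\p_1$ be the horizontal
coordinate, normalized by $dx=P_1$ at $o$. In horospherical coordinates,
the metric is $dt^2+e^{-2t}|dx|^2+e^{-4t}|\vartheta|^2$, where
$\vartheta$ is the vertical left invariant form on $N$. It follows that
$x$ is harmonic, that $\nabla dt=-P_1-2P_2$ at $o$, and that
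\begin{equation}\label{eigen}
\Delta y^s=s(Q-s)\,y^s,\qquad
\Delta(y^{s-1}dx)=(s-1)(Q-1-s)\,y^{s-1}dx .
\end{equation}

\begin{definition}
The {\bf principal series} $I_j(s)$ is the Harish-Chandra module of
$K$-finite, left $N$-invariant functions $f:G\to\p_j\otimes\C$ satisfying
$f(k\exp(t\xi)g)=e^{st}kf(g)$ for $k\in M$, under right translations.
\end{definition}

Integration over $K$ gives an invariant bilinear pairing of $I_j(s)$
with $I_j(Q-s)$, and $I_j(s)$ is unitary for $\Re s=\rho$. Evaluation at
$1\in G$ identifies $(I_j(s)\otimes W)^K$ with
$(\p_j\otimes W\otimes\C)^M$. Hence $C^0(I_j(s))=0$ for $j\neq0$, and
$C^1(I_j(s))$ is a line, spanned by the element $\alpha_j$ which equals
$P_j$ at $1$. Viewed as $\p_j$-valued forms on $X$,
\[
\alpha_0=y^{s-1}dy,\qquad \alpha_1=y^{s-1}dx .
\]
The principal series induced from other irreducible $M$-modules have
$C^1=0$.

\subsection{The Hermitian part of the covariant derivative}
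\label{hermitian}

Let $L=\p_0\oplus\p_2$ be the quaternionic or octonionic line through
$\xi$, and put $T_0=P_0+P_2-\frac1n\operatorname{Id}$. Denote by
$V\subset\operatorname{End}\p=\p\otimes\p$ the span of the $K$-conjugates
of $T_0$. For $\Sp(n,1)$, this is the space of traceless quaternionic
Hermitian matrices. For $F_4^{-20}$, it is spanned by the nine
anticommuting symmetric involutions of the
$\operatorname{Spin}(9)$-module $\R^{16}$, and $2T_0$ can be taken as one
of them. Let $\pr$ be the orthogonal projection onto $V$ for the trace
form.

\begin{claim}\label{linear}
The $M$-module $V$ contains $\p_0$ and $\p_1$ once, and does not contain
$\p_2$. For $\eta\in\p_j$, $j=0,1$, one has
$|\pr(\xi\otimes\eta)|^2=c_j|\eta|^2$, where
\[
c_0=\frac{n-1}{rn},\qquad c_1=\frac1{2r}.
\]
\end{claim}

\begin{proof}
Write $T\in V$ in blocks with respect to $L\oplus\p_1$. This gives an
orthogonal decomposition $T=cT_0+T_\zeta+T'$. Here $T_\zeta$ is
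off-diagonal and is determined by $\zeta=T_\zeta\xi$, which is an
arbitrary vector of $\p_1$. The term $T'$ is a traceless Hermitian
matrix on $\p_1$. It is absent for $n=2$, and otherwise ranges over a
nontrivial irreducible $\Sp(n-1)$-module on which the factor $\Sp(1)$ of
$M$ acts trivially. This proves the first assertion. The second follows
from $\langle\xi\otimes\eta,T\rangle=\langle T\xi,\eta\rangle$,
$|T_0|^2=r(1-\frac1n)$ and $|T_\zeta|^2=2r|\zeta|^2$.
\end{proof}

For a 1-form $\omega$, put $D\omega=\pr(\nabla\omega)$, and let
$B=D^*D$. Set
\[
\lambda_0=r(r-2)n,\qquad \lambda_1=2r(r-2)(n-1).
\]
Then $c_0\lambda_0=c_1\lambda_1$, and
\begin{equation}\label{lambda1}
\lambda_1=(a-1)(Q-1-a)=\kappa^2-(\rho-a)^2 .
\end{equation}

\begin{proposition}\label{bochner}
The operator $B$ vanishes on $C^1(I_2(s))$, and equals
$c_j(\Delta-\lambda_j)$ on $C^1(I_j(s))$ for $j=0,1$. Moreover,
\begin{equation}\label{Bd}
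B\,du=c_0\,d(\Delta-\lambda_0)u\qquad\text{for all }u\in C^\infty(X).
\end{equation}
\end{proposition}

\begin{proof}
The value of $D\alpha_j$ at $o$ lies in $(\p_j\otimes V\otimes\C)^M$. By
Claim \ref{linear}, this space is zero for $j=2$, and is spanned by
$\pr(\xi\otimes\alpha_j)$ for $j=0,1$. Since $\alpha_j$ is $y^s$ times a
form independent of $s$, we have
\[
D\alpha_j=(s-b_j)\pr(\xi\otimes\alpha_j)\quad\text{at }o,\qquad j=0,1,
\]
for some constants $b_j$. Pairing with the same expression for
$I_j(Q-s)$, we find that $B$ acts on $\alpha_j$ by
$c_j(s-b_j)(Q-s-b_j)$. By \eqref{eigen}, $B-c_j\Delta$ therefore acts by
a constant independent of $s$.

For $j=0$, we have $\nabla\alpha_0=s\,\xi\otimes\xi-P_1-2P_2$ at $o$. Its
inner product with $T_0$ is
\[
\Bigl(1-\frac1n\Bigr)s-2(r-1)+\frac Qn=\Bigl(1-\frac1n\Bigr)(s-r+2).
\]
Thus $b_0=r-2$, and the constant is $-c_0b_0(Q-b_0)=-c_0\lambda_0$.

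The difference of the two sides of \eqref{Bd} is now an invariant
differential operator which kills every $y^s$. If it were nonzero, the
leading term in $s$ would show that its principal symbol vanishes at
$\xi$. This is impossible, because $K$ is transitive on the unit sphere
of $\p$. We obtain \eqref{Bd}.

Finally, for $j=1$ and $s=1$, the form $\alpha_1=dx$ is the differential
of a harmonic function. By \eqref{Bd}, the constant for $j=1$ is
$-c_0\lambda_0=-c_1\lambda_1$.
\end{proof}

\subsection{Unitary representations}

\begin{corollary}\label{unitary}
Let $E$ be an irreducible unitary representation with $C^1(E)\neq0$.
Then $C^1(E)$ is a line $\C\alpha$, on which $\Delta$ and $B$ act by
scalars $\lambda$ and $\beta$ with $0\leq\beta\leq\lambda$. One of the
following holds.
\begin{description}
\item[(i)] $\alpha=du$, where $u$ spans $C^0(E)$.
\item[(ii)] $\delta\alpha=0$, and either $\beta=0$ or
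$\lambda\geq\lambda_1$.
\end{description}
If $E$ belongs to the discrete series or is contained in a unitary
principal series, then either $\beta=0$ or $\lambda\geq\kappa^2$.
\end{corollary}

\begin{proof}
By Casselman's subrepresentation theorem (\cite{Knapp}), the $K$-finite
vectors of $E$ embed in a principal series, necessarily some $I_j(s)$.
Unitarity gives $\beta=\|D\alpha\|^2/\|\alpha\|^2\geq0$ and
$\lambda\geq0$. By Proposition \ref{bochner}, $\beta=0$ for $j=2$, while
$\lambda\geq\lambda_j>0$ and $\beta\leq\lambda$ for $j=0,1$. If $j=0$,
then $\alpha$ is closed, so $\alpha=\lambda^{-1}d\delta\alpha$. If
$j\neq0$, then $\delta\alpha\in C^0(E)=0$.

For $\Re s=\rho$ and $j=0,1$, formula \eqref{eigen} gives
$\lambda\geq\kappa^2$. A discrete series representation of $G$ has a
regular integral infinitesimal character, so its Casimir eigenvalue is
nonnegative. By Kuga's formula this eigenvalue is $-\lambda$. Hence
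$\lambda=0$ and $\beta=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reproducing kernels}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Functions of the Laplacian}

We write the eigenvalues of $\Delta$ as $\lambda=\kappa^2-\nu^2$. If
$\lambda\geq0$, then $|\Re\nu|\leq\kappa$.

\begin{proposition}\label{calculus}
Let $\rho'>\rho$, and let $F$ be an even holomorphic function on the
strip $|\Re\nu|<\rho'$, with $|F(\nu)|\leq A|e^{\nu^2}|$. Then there is a
kernel $W_F$ on 1-forms with the following properties.
\begin{description}
\item[(i)] If $\omega$ is a bounded smooth 1-form with
$\Delta\omega=(\kappa^2-\nu^2)\omega$ and $|\Re\nu|\leq\kappa$, then
$W_F\omega=F(\nu)B\omega$.
\item[(ii)] On bounded smooth functions with bounded differential, the
composition $W_Fd$ is given by a kernel.
\item[(iii)] $\|W_F\|_1+\|W_Fd\|_1\leq CA$, where $C$ depends only on
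$G$ and $\rho'$.
\end{description}
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth even function supported in $[-R,R]$. Put
$\hat\chi(\nu)=\int\chi(t)e^{\nu t}dt$ and
\[
W[\chi]=B\int_\R\chi(t)\cos\bigl(t\sqrt{\Delta-\kappa^2}\,\bigr)\,dt .
\]
By finite propagation speed, $W[\chi]$ and $W[\chi]d$ have smooth kernels
supported within distance $R$. In particular, they act on all smooth
sections. If $\Delta\omega=(\kappa^2-\nu^2)\omega$, the solution of the
wave equation with initial data $(\omega,0)$ is $\cosh(\nu t)\omega$.
Hence $W[\chi]\omega=\hat\chi(\nu)B\omega$.

The Plancherel formula for $G$ involves only discrete series and unitary
principal series (\cite{Knapp}). By Corollary \ref{unitary}, in each of
them either $B=0$ or $\nu$ is imaginary. So the $L^2$-operator norms of
$(1+\Delta)^lW[\chi]$ and $(1+\Delta)^lW[\chi]d$ are at most
\[
C\sup_{\nu\in i\R}(1+|\nu|)^{2l+3}|\hat\chi(\nu)|
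\leq C'\sum_{i\leq2l+3}\|\chi^{(i)}\|_{L^1(\R)} .
\]
Fix $l>\frac14\dim X$. By the Sobolev inequality at $o$, the $L^2$-norms
of the two kernels satisfy the same bound. By Cauchy--Schwarz, their
$L^1$-norms are at most $Ce^{\rho R}$ times larger.

Now write $F=\hat\chi$. Fix $\rho''\in(\rho,\rho')$. Shifting the contour
in the inversion formula gives
$|\chi^{(i)}(t)|\leq C_iAe^{-\rho''|t|}$. Split $\chi=\sum_{R\geq1}\chi_R$
by an even partition of unity with uniformly bounded derivatives, with
$\chi_R$ supported in $R-2\leq|t|\leq R$. The $L^1$-norms of $W[\chi_R]$
and $W[\chi_R]d$ are at most $CAe^{(\rho-\rho'')R}$. The sum
$W_F=\sum_RW[\chi_R]$ has all the required properties.
\end{proof}

\subsection{Chebyshev multipliers}

\begin{lemma}\label{chebyshev}
Let $\theta>\theta_*$. There are $\rho'>\rho$, $\theta'\in(0,\theta)$ and
even holomorphic functions $F_m$, $m\geq1$, on the strip
$|\Re\nu|<\rho'$, such that $F_m(\kappa)=1$ and, with
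$\lambda=\kappa^2-\nu^2$,
\begin{align}
|F_m(\nu)|&\leq2e^{m\theta'}|e^{-\lambda}|
&&\text{on the whole strip},\label{big}\\
|F_m(\nu)|&\leq2e^{m(\theta'-1)}e^{-\lambda}
&&\text{for real }\lambda\geq\lambda_1.\label{small}
\end{align}
\end{lemma}

\begin{proof}
Consider the even function
\[
w(\nu)=\frac{\cos(\pi\nu/2\rho')}{\cos(\pi(\rho-a)/2\rho')},
\]
which has positive real part on the strip. Since $0\leq\rho-a<\kappa$, we
have $w(\kappa)=\sin(\pi\theta'/2)$ for some $\theta'\in(0,1)$. By
\eqref{threshold}, $\theta'\to\theta_*$ as $\rho'\to\rho$. Choose $\rho'$
so that $\theta'<\theta$.

On the half-plane $\Re w>0$, the function $(\arccos w)^2$ is single
valued and holomorphic, and $|\Re\arccos w|<\pi/2$. Therefore
\[
H_m(\nu)=\cosh\Bigl(\frac{2m}\pi\arccos w(\nu)\Bigr)
\]
is even and holomorphic, and $|H_m|\leq e^m$. If $\lambda\geq\lambda_1$,
then $\nu^2\leq(\rho-a)^2$ by \eqref{lambda1}. In this case $w\geq1$,
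$\arccos w$ is imaginary, and $|H_m|\leq1$. Finally,
$H_m(\kappa)=\cosh\bigl(m(1-\theta')\bigr)$. Put
$F_m=e^{-\lambda}H_m/H_m(\kappa)$.
\end{proof}

\subsection{Removing the exact forms}

In case (i) of Corollary \ref{unitary}, the eigenvalue $\lambda$ can be
smaller than $\lambda_1$. We suppress these forms with a random walk,
which costs little in the $L^1$-norm.

By property (T), there is a smooth, compactly supported,
bi-$K$-invariant probability density $\mu$ on $G$ such that
\begin{equation}\label{gap}
\|\sigma(\mu)\|\leq e^{-1}
\end{equation}
for every unitary $\sigma$ without nonzero invariant vectors. Indeed, a
high convolution power of any such density will do
(\cite[Chapter 6]{BHV}).

Let $\gamma$ be the compactly supported radial function on $X$ defined by
\[
-\gamma'(t)\cdot\operatorname{area}(\partial B_t)=1-\mu(B_t),
\]
where $B_t$ is the ball of radius $t$ about $o$. Both $\gamma$ and
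$d\gamma$ are integrable. Regard $\mu$ and $\gamma$ as convolution
operators on functions. Then $\gamma\Delta=1-\mu$, and $\gamma\delta$ is
given by a kernel.

\begin{proposition}\label{kernels}
Let $\theta>\theta_*$. There are kernels $S_m$ on 1-forms such that
\begin{description}
\item[(i)] $S_m\,du=du$ for every harmonic function $u$ on $X$ with
bounded differential;
\item[(ii)] $\|S_m\|_1^{1-\theta}\|S_m\|_*^{\theta}\to0$ as
$m\to\infty$.
\end{description}
\end{proposition}

\begin{proof}
Take $F_m$ from Lemma \ref{chebyshev}, and let $W_m=W_{F_m}$. Put
\[
S_m=-\frac1{c_0\lambda_0}
\Bigl(W_m-(W_md)(1+\mu+\dots+\mu^{m-1})(\gamma\delta)\Bigr).
\]
The second term vanishes on coclosed forms. If $u$ is harmonic, then
$du$ is coclosed, $\Delta du=0$, and $B\,du=-c_0\lambda_0\,du$ by
\eqref{Bd}. Since $F_m(\kappa)=1$, we obtain (i).

By Proposition \ref{calculus} and \eqref{big},
\begin{equation}\label{Sone}
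\|S_m\|_1\leq Cm\,e^{m\theta'} .
\end{equation}
Now let $\sigma$ be irreducible and unitary, and let
$\alpha,\lambda,\beta$ be as in Corollary \ref{unitary}. In case (ii) of
that corollary,
\[
-c_0\lambda_0\,\sigma(S_m)\alpha=F_m(\nu)\beta\,\alpha ,
\]
and either $\beta=0$ or \eqref{small} applies. In case (i), we have
$\alpha=du$ and $\gamma\delta\alpha=(1-\mu)u$. The representation is
nontrivial, so $\sigma(\mu)u=\varepsilon u$ with
$|\varepsilon|\leq e^{-1}$. The sum telescopes, and
\[
-c_0\lambda_0\,\sigma(S_m)\alpha=W_md\,\mu^mu
=\varepsilon^mF_m(\nu)\beta\,\alpha .
\]
Here we use \eqref{big}. In both cases the scalar has absolute value at
most $2\lambda e^{-\lambda}e^{m(\theta'-1)}$. Therefore
\begin{equation}\label{Sstar}
\|S_m\|_*\leq Ce^{m(\theta'-1)} .
\end{equation}
By \eqref{Sone} and \eqref{Sstar}, the product in (ii) is at most
$Cm\,e^{m(\theta'-\theta)}$, which tends to zero.
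\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The fixed point theorem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Harmonic orbits}

\begin{lemma}\label{harmonic}
Let $\tau$ be an affine action of $G$ on $E$ whose linear part $\sigma$
is $\theta$-unitary for some $\theta>0$. Then there is a $K$-fixed point
$v\in E$ whose orbit map $u:X\to E$, $u(go)=\tau(g)v$, is smooth and
harmonic.
\end{lemma}

\begin{proof}
For any probability density $f$, \eqref{gap} gives
$\|\mu^j*f-\mu^j\|_*\leq2e^{-j}$. Hence
\[
\|\sigma(\mu)^j\sigma(f)-\sigma(\mu)^j\|\leq2Ce^{-\theta j}.
\]
Taking $f=\mu$, we see that $\sigma(\mu)^j$ converges exponentially fast
to an operator $P$. Taking for $f$ a right translate of $\mu$, we obtain
$P\sigma(g)=P$ for all $g\in G$.

Let $b(g)=\tau(g)0$. Then $Pb$ is a continuous homomorphism from $G$ to
the additive group of $E$, hence is zero. Put $b_\mu=\int b\,d\mu$. Since
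$Pb_\mu=0$, the series $v=\sum_{j\geq0}\sigma(\mu)^jb_\mu$ converges, and
\[
v=\sigma(\mu)v+b_\mu=\int_G\tau(h)v\;d\mu(h).
\]
It follows that $v$ is $K$-fixed, that $u$ is smooth, and that
$\mu u=u$.

By equivariance, $\Delta u(go)=\sigma(g)v'$, where $v'=\Delta u(o)$. As
$\mu$ commutes with $\Delta$, we have $\sigma(\mu)v'=v'$, so $v'=Pv'$.
But $Pu$ is constant, and therefore $Pv'=0$.
\end{proof}

\subsection{Fixed points above the threshold}

\begin{theorem}\label{fixed}
Let $\theta>\theta_*$. Every affine action of $G$ with $\theta$-unitary
linear part $\sigma$ has a fixed point.
\end{theorem}

\begin{proof}
Take $u$ from Lemma \ref{harmonic}, and let
$\alpha=du(o)\in(E\otimes\p)^K$. Then $du$ is the bounded section
$g\mapsto\sigma(g)\alpha$. Apply Proposition \ref{kernels} (i) to the
functions $\ell\circ u$, $\ell\in E^*$. This gives
$\sigma(S_m)\alpha=\alpha$ for all $m$. Applying \eqref{theta} to each
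matrix entry of $S_m$, we find
\[
\|\alpha\|\leq C\,\|S_m\|_1^{1-\theta}\|S_m\|_*^\theta\,\|\alpha\|.
\]
By Proposition \ref{kernels} (ii), $\alpha=0$. So $u$ is constant, and
its value is a fixed point.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Actions without fixed points}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{A holomorphic family of matrix coefficients}

We need the existence of the complementary series attached to $\p_1$.
It is used only in this section, and for $\Sp(2,1)$ the statement is
empty.

\begin{theorem}\label{complementary}
The module $I_1(s)$ is unitarizable for real $s$ with $a<s<Q-a$. In other
words, this holds for $|s-\rho|<2n-4$ when $G=\Sp(n,1)$, and for
$|s-\rho|<2$ when $G=F_4^{-20}$.
\end{theorem}

\begin{proof}
See \cite{KS}, and the lists in \cite{BS} and \cite{BSB}.
\end{proof}

Fix a unit vector $\eta\in\p$. Consider the 1-form on $X$ and the function
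on $G$ given by
\[
\omega_s=c\int_Kk^*\langle y^{s-1}dx,\,P_1k\eta\rangle\,dk,
\qquad \phi_s(g)=\langle\omega_s(g),\eta\rangle .
\]
Here $c=\dim\p/\dim\p_1$, so that $\phi_s(1)=1$. They depend
holomorphically on $s$.

\begin{claim}\label{family}
The following assertions hold.
\begin{description}
\item[(i)] $|\phi_s|\leq c$ for $0\leq\Re s\leq\rho$, and
$\phi_s\in C_0(G)$ for $0<\Re s\leq\rho$.
\item[(ii)] $\phi_s$ is positive definite for $s$ in the cross
\eqref{cross}.
\item[(iii)] $\omega_1=dh$ for a nonconstant harmonic function $h$ on
$X$, and $|dh|\leq Ce^{-\operatorname{dist}(o,\cdot)}$.
\end{description}
\end{claim}

\begin{proof}
We have $|\omega_s(g)|\leq c\int_Ky(kgo)^{\Re s}dk$. This integral is an
elementary spherical function. It is at most $1$ for
$0\leq\Re s\leq\rho$, it tends to zero at infinity if moreover
$\Re s>0$, and it is $O(e^{-\Re s\cdot\operatorname{dist}(o,go)})$ for
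$\Re s<\rho$. This gives (i) and the estimate in (iii).

The function $\phi_s$ is the matrix coefficient, for the inner product of
$L^2(K)$, of a unit vector in the $K$-type $\p$ of $I_1(s)$, namely
$k\mapsto\sqrt c\,P_1k\eta$. This $K$-type has multiplicity one. So
$\phi_s$ is also the normalized coefficient for any invariant inner
product. Now (ii) follows from Theorem \ref{complementary}, by a limit at
the endpoints.

Finally, $h=c\int_Kk^*\langle x,P_1k\eta\rangle\,dk$ is harmonic, and
$dh=\omega_1$ is nonzero at $o$.
\end{proof}

\subsection{The interpolation couple}

\begin{theorem}\label{sharp}
Assertions (ii) and (iii) of Theorem \ref{main} hold, with $E_0=C_0(G)$
and $G$ acting by right translations $R(g)$.
\end{theorem}

\begin{proof}
The function $\sin(\pi z/2)$ maps the strip $0<\Re z<1$ conformally onto
$\{\Re w>0\}\setminus[1,\infty)$. Hence the equation
\[
\sin\frac{\pi s(z)}Q=\sin\frac{\pi a}Q\,\sin\frac{\pi z}2
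\]
defines a holomorphic map from this strip to $0<\Re s<\rho$, continuous
up to the boundary. It sends the line $\Re z=1$ into the cross
\eqref{cross}, and $s(\theta_*)=1$.

Let $m_0$ and $m_1$ be the parts of the harmonic measure of the point
$\theta_*$ carried by the lines $\Re z=0$ and $\Re z=1$. By Claim
\ref{family}, the function $\psi=\int\phi_{s(z)}\,dm_1(z)$ is positive
definite and lies in $C_0(G)$. Write
$\psi(g)=\langle\sigma(g)v,v\rangle$, with $\sigma$ unitary and $v$
cyclic; then $\|v\|\leq1$. Let $E_1$ be the Hilbert space of functions
$g\mapsto\langle\sigma(g)v',v\rangle$, with the norm $\|v'\|$. It embeds
continuously in $E_0=C_0(G)$, and $R$ is unitary on it.

For a measurable function $q$ with $0\leq q\leq1$, the positive definite
function $\int q(z)\phi_{s(z)}\,dm_1$ is dominated by $\psi$. So it
equals $\langle\sigma(g)Tv,v\rangle$ with $0\leq T\leq1$. For a bounded
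complex $q$, this gives
\[
\Bigl\|\int q(z)\phi_{s(z)}\,dm_1\Bigr\|_{E_1}\leq4\sup|q| .
\]
For $t>0$ and $g\in G$, apply the Poisson formula to the bounded
holomorphic function $t^{\theta_*-z}\phi_{s(z)}(g)$. We obtain
$\phi_1=f_0+f_1$, where
\[
f_i=\int t^{\theta_*-z}\phi_{s(z)}\,dm_i,\qquad
\|f_0\|_\infty\leq c\,t^{\theta_*},\qquad
\|f_1\|_{E_1}\leq4t^{\theta_*-1}.
\]
Also, $f_0=\phi_1-f_1\in E_0$. Thus
$\|f_0\|_{E_0}+t\|f_1\|_{E_1}\leq(c+4)t^{\theta_*}$ for all $t$, which
means that $\phi_1$ lies in the real interpolation space
$(E_0,E_1)_{\theta_*,\infty}$.

On this space $R$ is isometric, and
$\|R(f)\|\leq\|f\|_1^{1-\theta_*}\|f\|_*^{\theta_*}$ by interpolation
(\cite{BL}). Let $E$ be the closed subspace of vectors with continuous
orbit map. It is a $\theta_*$-unitary representation. There is
$f\in C_c(G)$ with $R(f)\phi_1=\phi_1$. Indeed, take a $K$-central
approximate identity and convolve it with the idempotent of the $K$-type
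$\p$; the result acts on this $K$-type of $I_1(1)$ by a nonzero scalar.
Since translation is continuous on $L^1(G)$, it follows that
$\phi_1\in E$.

For $Y\in\p$, the function $\phi^Y=\langle dh(\cdot),Y\rangle$ on $G$ is
a multiple of a $K$-translate of $\phi_1$, so it lies in $E$. For
$g=\exp(Y)k$,
\[
R(g)h-h=\int_0^1R(\exp tY)\phi^Y\,dt\in E,
\]
and this vector depends continuously on $g$. Therefore right translations
define an affine action on $h+E$. A fixed point would be a constant
function. As $E\subset C_0(G)$, the harmonic function $h$ would then have
a limit at infinity. By the maximum principle it would be constant,
contrary to Claim \ref{family}. This proves Theorem \ref{main} (ii).

Since $E_1\subset E_0$, for $\theta<\theta_*$ there are continuous
inclusions (\cite{BL})
\[
E\subset(E_0,E_1)_{\theta,1}\subset[E_0,E_1]_\theta\subset C_0(G).
\]
The representation on $[E_0,E_1]_\theta$ is strongly continuous, because
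$E_1$ is dense. The same argument applied to $h+[E_0,E_1]_\theta$ proves
Theorem \ref{main} (iii).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Noncommutative $L^p$-spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Complex Mazur maps}

Let $\M$ be a von Neumann algebra. For $0<\Re z\leq1$, denote by $L_z$
the Banach space of measurable operators affiliated with the core of
$\M$ which are homogeneous of degree $z$ under the dual action
(\cite{Terp}, \cite{Yamagami}, \cite{FT}). Thus $L^p(\M)=L_{1/p}$, and
$L_z$ is a Hilbert space for $\Re z=\frac12$. For $0<\Re z<1$, the
pairing $\tr(xx')$ of $L_z$ with $L_{1-z}$ satisfies H\"older's
inequality, and it identifies $L^p(\M)^*$ with $L^{p'}(\M)$, where
$\frac1p+\frac1{p'}=1$.

\begin{theorem}\label{sherman}
Let $T$ be a surjective linear isometry of $L^p(\M)$, $1<p<\infty$,
$p\neq2$. There are a unitary $w\in\M$ and a Jordan $*$-automorphism $J$
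of $\M$ such that $T(\psi^{1/p})=w(\psi\circ J^{-1})^{1/p}$ for all
positive normal functionals $\psi$.
\end{theorem}

\begin{proof}
See \cite{Sherman}.
\end{proof}

The next argument extends to complex exponents the conjugation by Mazur
maps used in \cite{Olivier}.

\begin{proposition}\label{mazur}
Every representation $\sigma$ of $G$ on $L^p(\M)$, $1<p<\infty$, is
$\theta$-unitary with $\theta=2\min(1/p,1/p')$.
\end{proposition}

\begin{proof}
We may assume that $p\neq2$. Using the polar decomposition $x=v|x|$,
define a bijection $\mathfrak m_z:L^p(\M)\to L_z$ by
$\mathfrak m_z(x)=v|x|^{pz}$. It preserves the unit spheres.

By Kadison's theorem, a Jordan $*$-automorphism is the direct sum of an
isomorphism and an anti-isomorphism of central summands. Both extend to
the cores and induce linear isometries of all the spaces $L_z$. These
isometries commute with $\mathfrak m_z$, because $v|x|^{pz}=|x^*|^{pz}v$.
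So does left multiplication by a unitary. By Theorem \ref{sherman}, the
maps $\mathfrak m_z\sigma(g)\mathfrak m_z^{-1}$ are therefore linear
isometries of $L_z$.

Take unit vectors $x\in L^p(\M)$ and $x'=v'|x'|\in L^{p'}(\M)$, and put
\[
\Phi_z(g)=\tr\Bigl(\mathfrak m_z(\sigma(g)x)\;v'|x'|^{p'(1-z)}\Bigr),
\qquad0<\Re z<1 .
\]
This function is holomorphic in $z$ and bounded by $1$, and
$\Phi_{1/p}(g)=\tr\bigl((\sigma(g)x)x'\bigr)$. For real $z$ it is
continuous in $g$, since the Mazur map is continuous (\cite{Ricard}). By
Vitali's theorem, it is continuous in $g$ for every $z$.

For $\Re z=\frac12$, the function $\Phi_z$ is a coefficient of norm at
most $1$ of a unitary representation of $G$, viewed as a discrete group.
Being continuous, it is a coefficient of norm at most $1$ of a continuous
unitary representation (\cite{Eymard}). Thus $|\int f\Phi_z|\leq\|f\|_1$
on the whole strip, and $|\int f\Phi_z|\leq\|f\|_*$ on its middle line.
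The three lines theorem at $z=1/p$ gives \eqref{theta} with $C=1$.
\end{proof}

\subsection{Fixed points for $G$ and its lattices}\label{ncproof}

We now prove Theorem \ref{mainnc}. The condition
$\frac{p_*}{p_*-1}<p<p_*$ means that $2\min(1/p,1/p')>\theta_*$. So the
assertion for $G$ follows from Proposition \ref{mazur} and Theorem
\ref{fixed}. In particular, $p_G\geq p_*$.

Let $\Gamma\subset G$ be a lattice. By Theorem \ref{known}, it is
$L^p$-integrable. An affine action of $\Gamma$ on $L^p(\M)$ therefore
induces an affine action of $G$ on
\[
L^p\bigl(G/\Gamma;L^p(\M)\bigr)\cong
L^p\bigl(L^\infty(G/\Gamma)\mathbin{\bar\otimes}\M\bigr),
\]
and a fixed point of the induced action gives a fixed point of $\Gamma$
(\cite[Section 8]{BFGM}). This proves the assertion for $\Gamma$.

For $\Sp(2,1)$, we have $a=Q/2$, so $p_*=Q=10$. For $p\geq10$, Theorem
\ref{known} provides actions of $G$ and of its lattices without fixed
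points, already on commutative $L^p$-spaces. Theorem \ref{mainnc} is
proven. \hfill$\blacksquare$

\subsection{Commutators in Schatten classes}

\begin{corollary}\label{schatten}
Let $\Gamma\subset G$ be a lattice, $U$ a unitary representation of
$\Gamma$, and $2\leq p<p_*$. Suppose that a bounded operator $T$
satisfies $[U(g),T]\in S^p$ for all $g\in\Gamma$. Then $T+Z$ commutes
with $U(\Gamma)$ for some $Z\in S^p$. For cocompact lattices in
$\Sp(2,1)$, the bound $p_*=10$ cannot be increased.
\end{corollary}

\begin{proof}
Conjugation defines an affine action of $\Gamma$ on $T+S^p$, and it has
a fixed point by Theorem \ref{mainnc}.

Now let $\Gamma$ be cocompact and $p>Q$. Let $U$ be the right regular
representation, and let $T$ be multiplication by $h(go)$ on
$\ell^2(\Gamma)$, with $h$ as in Claim \ref{family}. The estimate for
$dh$ shows that $T$ is bounded. A ball of radius $R$ contains
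$O(e^{QR})$ orbit points, so it also shows that $[U(g),T]\in S^p$.
Suppose that $T+Z$ commutes with $U(\Gamma)$, with $Z$ compact. Then the
diagonal of $T+Z$ is constant, so $h$ has a limit at infinity along
$\Gamma o$. Since $dh\to0$ and $\Gamma$ is cocompact, $h$ has the same
limit on $X$. This contradicts the maximum principle.
\end{proof}

\end{document}
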